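\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand\diag{\operatorname{diag}}
\newcommand\tr{\operatorname{tr}}
\newcommand\rank{\operatorname{rank}}
\newcommand\dist{\operatorname{dist}}
\newcommand\C{\mathbb{C}}
\newcommand\eps{\varepsilon}

\begin{document}

\title[Comparison in Amalgamated Free Products]{On Comparison in Some Reduced Amalgamated Free Product $C^*$-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider reduced amalgamated free products that satisfy Avitzour's condition and a tameness assumption. The latter holds under Ivanov's hypotheses, and also whenever the Avitzour unitaries normalize the amalgam. We show that every element of ${\bf K_0}$ which is strictly positive on all traces is the class of a projection. For simple algebras, with any number of traces, we give a necessary and sufficient condition for strict comparison. The same method shows that the reduced crossed product of every minimal action of a nonabelian free group, or of a $C^*$-simple Baumslag--Solitar group, is pure, and either has stable rank one or is purely infinite. Finally we construct a simple, monotracial, tame amalgamated free product without strict comparison.
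\end{abstract}

\maketitle

\section{Introduction}

Building on the work of Powers \cite{P75}, Avitzour \cite{A82} proved that a reduced free product is simple and has a unique trace if its factors contain three suitable unitaries. Under the same condition Dykema and R\o rdam \cite{DR98}, extending \cite{ABH91}, determined the order on the part of ${\bf K_0}$ that comes from the factors. Ivanov \cite{I07} carried both results over to Voiculescu's reduced amalgamated free products \cite{V85}. He needed an additional hypothesis: unitaries must conjugate the amalgam $B$ away from itself.

Strict comparison became accessible through Robert's notion of selflessness \cite{R25} and the papers \cite{AGKP25,O25}. Selflessness was proved for classes of amalgamated free products by Gao, Kunnawalkam Elayavalli, Patchell and Teryoshin \cite{GKPT26} and by Klisse and Pagliero \cite{KP26}, again by conjugating $B$ away. Such hypotheses leave room for at most one trace. The authors of \cite{GKPT26} ask for optimal conditions, for comparison results in the presence of many traces, and whether non-simplicity and multiple traces are the only obstructions to selflessness.

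We address these questions for \emph{tame} amalgamated free products (Definition \ref{def:tame}). This class contains the algebras of \cite[Theorem 3.5]{I07}. It also contains, with no restriction on $B$, all those whose Avitzour unitaries normalize $B$. Theorem \ref{thm:K0} says that an element of ${\bf K_0}$ is positive as soon as it is strictly positive on all traces; simplicity is not needed. Theorem \ref{thm:crit} says that a simple tame product has strict comparison if and only if every nonzero $b\in B_+$ has invertible expectation $E(x^*bx)$ for a suitable linear combination $x$ of words. Theorem \ref{thm:example} shows that this can fail for a simple algebra with a unique trace, so the last question above has a negative answer. We do not know whether tameness can be omitted.

The method also applies to crossed products by groups with an extreme boundary. For the reduced algebras of such groups selflessness was studied by Ozawa \cite{O25} and Arimoto \cite{Ar26}. For crossed products, stable rank one, selflessness or pure infiniteness was known for generic, special or amenable actions \cite{BGK25,B26,GGKN23}; see also \cite{GJKPR26}. When the boundary is topologically free, Corollary \ref{cor:minimal} covers all minimal actions on all compact spaces.

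\section{The Reduced Amalgamated Free Product and Preliminaries}\label{S:2}

For a unital $C^*$-algebra $A$ let $T(A)$ be the set of tracial states, extended to matrices without normalization. We write $\precsim$ for Cuntz subequivalence and $d_\tau(a)=\lim_n\tau(a^{1/n})$. A simple $A$ has \emph{strict comparison} if $a\precsim b$ for all $a,b\in M_k(A)_+$ with $b\neq0$ and $d_\tau(a)<d_\tau(b)$ for every $\tau\in T(A)$. If $T(A)=\emptyset$, this says that $A$ is purely infinite. An algebra is \emph{pure} if its Cuntz semigroup is almost unperforated and almost divisible.

Let $B\subset A_i$, $i=1,2$, be unital inclusions with conditional expectations $E_i$ whose KSGNS representations are faithful, and let $A_i^\circ=\ker E_i$. The reduced amalgamated free product $(A,E)=(A_1,E_1)*(A_2,E_2)$ acts faithfully on the free product Hilbert $B$-module $M$, and $E(a)=\langle\hat1,a\hat1\rangle$; see \cite[\S2]{I07}. A \emph{reduced word} is a nonempty product of letters taken alternately from $A_1^\circ$ and $A_2^\circ$. The span $\C(A)$ of $B$ and the reduced words is dense in $A$. We denote by $\Lambda$ the span of the reduced words that end in $A_1^\circ$.

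Let $e_2\in\mathcal L(M)$ be the projection onto the closed span of the words that begin in $A_1^\circ$, and put $e=e_1=1-e_2$. These projections commute with $B$, we have $e\hat 1=\hat 1$, and (cf.\ \cite{Ha19})
\begin{equation}\label{eq:jones}
e_iae_i=E(a)e_i\qquad(a\in A_i).
\end{equation}
Hence a reduced word that begins in $A_i^\circ$ and ends in $A_j^\circ$ maps $e_jM$ into $(1-e_i)M$.

\begin{lemma}\label{lem:words}
Let $x,y$ be reduced words ending in $A_1^\circ$, with $x$ not longer than $y$. If they begin in different algebras, then $ex^*ye=0$. Otherwise write $y=y'y''$, with $y'$ of the same length as $x$. Then $ex^*ye=E(x^*y')y''e$.
\end{lemma}

\begin{proof}
In the first case $xe$ and $ye$ have orthogonal ranges. In the second let $x=ax_1$ and $y=cy_1$, with $a,c\in A_i^\circ$. The ranges of $x_1e$ and $y_1e$ lie in $e_iM$, so $ex^*ye=ex_1^*E(a^*c)y_1e$ by (\ref{eq:jones}). Now use induction.
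\end{proof}

Whenever $A$ is an amalgamated free product we assume \emph{Avitzour's condition}, which is condition (9) of \cite{I07} up to taking adjoints:
\begin{equation}\label{eq:av}
\text{there are unitaries } u\in A_1^\circ,\ v_0,v_1\in A_2^\circ \text{ with } E(v_0^*v_1)=0.
\end{equation}
Call a reduced word $w$ \emph{admissible} if its letters are unitaries, it begins in $A_2^\circ$ and it ends in $A_1^\circ$. Then $V_w=we$ is an isometry of $eM$. We have $V_wV_{w'}=V_{ww'}$, and $V_w^*bV_w=E(w^*bw)e$ for $b\in B$. Put $t_s=v_su$ and $V_s=t_se$ for $s=0,1$. By Lemma \ref{lem:words}, $V_0^*V_1=0$.

Following Avitzour, put also $\zeta=v_1uv_0^*$. For $k\ne0$ the power $\zeta^k$ is a reduced word that begins and ends in $A_2^\circ$. Therefore
\begin{equation}\label{eq:zeta}
e_2\zeta^ke_2=0\qquad(k\neq0),
\end{equation}
and the projections $\zeta^ke_2\zeta^{-k}$, $k\in\mathbb Z$, are mutually orthogonal.

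\begin{lemma}\label{lem:trace}
$|\tau(a)|\le\|e_iae_i\|$ for all $a\in A$, $\tau\in T(A)$ and $i=1,2$.
\end{lemma}

\begin{proof}
Let $g_k=\zeta^k$ if $i=1$, and $g_k=\zeta^ku$ if $i=2$. The projections $g_k(1-e_i)g_k^*$ are mutually orthogonal. If a state $\psi$ of $\mathcal L(M)$ extends $\tau$, its values on them tend to $0$. Hence $\tau(a)=\psi(g_kag_k^*)=\psi(g_ke_iae_ig_k^*)+o(1)$.
\end{proof}

\begin{lemma}\label{lem:reduce}
Let $a\in\C(A)$. For all large $n$ we have $at_0^n\in\Lambda$, and $V_0^{*n}aV_0^n$ is a finite sum of terms $be$, $bV_0^p$ and $(bV_0^p)^*$, with $b\in B$ and $p\ge1$.
\end{lemma}

\begin{proof}
Let the words in $a$ have length at most $\ell$, where $\ell\ge1$. Reducing $at_0^\ell$ uses up at most $\ell$ of the $2\ell$ letters of $t_0^\ell$. So for $n\ge2\ell$ the element $at_0^n$ is a sum of reduced words $y=xt_0^{n-\ell}$ of length at most $2n+\ell$. Apply Lemma \ref{lem:words} to $t_0^n$ and $y$. If they begin in the same algebra, the excess of the longer word over the shorter one is a power of $t_0$.
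\end{proof}

\begin{defn}\label{def:tame}
The product $A$ is \emph{tame} if there is a unital $C^*$-subalgebra $B_0\subset B$, normalized by $u,v_0,v_1$, with the following property. For every finite $F\subset A$ and $\eps>0$ there is an admissible word $w$ such that
$$\dist(ew^*awe,\,B_0e)<\eps\qquad(a\in F).$$
\end{defn}

\begin{prop}\label{prop:tame}
$A$ is tame in each of the following cases.
\begin{enumerate}
\item[(a)] The unitaries $u,v_0,v_1$ normalize $B$. Here $B_0=B$.
\item[(b)] There is a state $\phi=\phi\circ E$ of $A$ whose centralizer contains $u,v_0,v_1$. Moreover, for every finite $F\subset B$ and $\eps>0$ there is a reduced word $w$, whose letters are unitaries in the centralizer, with $\|E(w^*bw)-\phi(b)1\|<\eps$ for $b\in F$. Here $B_0=\C$.
\end{enumerate}
In case (b) we can arrange that $\|ew^*awe-\phi(a)e\|<\eps$ in Definition \ref{def:tame}, and $T(A)\subset\{\phi\}$.
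\end{prop}

\begin{proof}
It is enough to consider finite subsets of $\C(A)$.

(a) We have $V_1^*bV_0^pV_1=(t_1^*bt_1)V_1^*V_0^pV_1=0$ for $p\ge1$. By Lemma \ref{lem:reduce} we may take $w=t_0^nt_1$.

(b) The word in the hypothesis can be taken admissible. Indeed, apply the hypothesis to $F\cup E(v_0^*Fv_0)$, then put $v_0$ in front of $w$ and $u$ behind it as needed.

For $p\ge1$ let $\mathcal E_p$ be the span of the operators $xe$, where $x$ is a reduced word of length $2p$ ending in $A_1^\circ$. By Lemma \ref{lem:words} the contraction $d\mapsto V_w^*dV_w$ preserves $Be$, $\mathcal E_p$ and $\mathcal E_p^*$. Let $0\ne d\in\mathcal E_p$. Then $V_s^{*p}d=b_se$ with $b_s\in B$, and $b_0^*b_0+b_1^*b_1\le\|d\|^2$. Choose $s$ with $\phi(b_s^*b_s)\le\frac12\|d\|^2$. Applying the hypothesis to $E(t_s^{-p}b_s^*b_st_s^p)$, we find an admissible $w'$ with $\|b_sV_s^pV_{w'}\|^2\le\frac34\|d\|^2$. For $w=t_s^pw'$ this gives
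$$\|V_w^*dV_w\|^2=\|V_{w'}^*b_sV_s^pV_{w'}\|^2\le\tfrac34\|d\|^2.$$

Now start from Lemma \ref{lem:reduce}. Finitely many such compressions make all the terms in $\mathcal E_p$ and $\mathcal E_p^*$ as small as we wish. One more brings the terms in $Be$ close to $\C e$. The resulting word $w$ is in the centralizer. So $\|ew^*awe-\lambda e\|<\eps$ implies $|\phi(a)-\lambda|<\eps$. By Lemma \ref{lem:trace} it also implies $|\tau(a)-\lambda|<\eps$ for $\tau\in T(A)$. The last assertions follow.
\end{proof}

Case (b) is an approximate form of condition (8) of \cite{I07}. Case (a) includes $C\rtimes_r(G_1*G_2)=(C\rtimes_rG_1)*_C(C\rtimes_rG_2)$ for every action on a unital $C^*$-algebra $C$, provided that $|G_1|\ge2$ and $|G_2|\ge3$.

Our comparison results rest on the following property. It is modelled on the PHP property of \cite{O25,HKPR25}, with the scalars replaced by a commutant.

\begin{defn}
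Let $A\subset\mathcal L$ be a unital inclusion of $C^*$-algebras and $e\in\mathcal L$ a nonzero projection. The pair $(A,e)$ has \emph{property (P)} if for every finite $F\subset A$, $n\ge1$ and $\delta>0$ there are unitaries $h_1,\dots,h_n\in A$, mutually orthogonal projections $Q_1,\dots,Q_n\in\mathcal L$, and elements $\beta_i(a)\in A\cap\{Q_1,\dots,Q_n\}'$ such that $T_i=h_i(1-Q_i)$ satisfies
$$eT_i=T_i,\qquad\|T_i^*aT_j-\delta_{ij}\beta_i(a)(1-Q_i)\|<\delta\qquad(a\in F,\ 1\le i,j\le n).$$
\end{defn}

An \emph{extreme boundary} of a discrete group $G$ is a compact Hausdorff $G$-space $Y$, with more than two points, such that for all nonempty open $U,V$ some $g\in G$ maps $Y\setminus U$ into $V$. Such a space has no isolated points. Bass--Serre theory provides one for every non-ascending HNN extension and every \emph{nondegenerate} amalgam $G_1*_HG_2$, meaning that $[G_1:H]\ge2$ and $[G_2:H]\ge3$; see \cite{BIO20}.

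Given $Y$, represent $C\rtimes_rG$ regularly on $\mathcal H\otimes\ell^2(G)$ and fix $y_0\in Y$. For $U\subset Y$ let $P_U$ be the projection onto $\mathcal H\otimes\ell^2(\{g:gy_0\in U\})$. It commutes with $C$, and $\lambda_gP_U\lambda_g^*=P_{gU}$. In this setting we put $e=P_{U_0}$, where $U_0$ is a fixed nonempty open set that is not dense.

\begin{prop}\label{prop:P}
$(A,e)$ has property (P) if $A$ is a tame amalgamated free product. It also has property (P) if $A=C\rtimes_rG$, where $C$ is any unital $G$-$C^*$-algebra and $G$ has an extreme boundary.
\end{prop}

\begin{proof}
In the first case choose $w$ and $b_a\in B_0$ with $\|ew^*awe-b_ae\|<\delta$ for $a\in F$. Put $Q_i=\zeta^ie_2\zeta^{-i}$, $g_i=\zeta^iu\zeta^{-i}$ and $h_i=wg_i$. The operator $g_i(1-Q_i)=\zeta^ie_2ue_1\zeta^{-i}$ has range in $Q_iM\subset eM$. The algebra $B_0$ is normalized by $\zeta$ and $u$, so it commutes with every $Q_j$. Hence $\beta_i(a)=g_i^*b_ag_i\in B_0$ has the required properties.

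In the second case we may assume that $F$ consists of elements $c\lambda_g$, with $g$ in a finite set $S$. Shrinking $U_0$ finitely many times, we get a nonempty open $U\subset U_0$ such that each $g\in S$ either fixes $U$ pointwise or satisfies $gU\cap U=\emptyset$. Take disjoint nonempty open sets $U_1,\dots,U_n\subset U$, and $g_i\in G$ with $g_i(Y\setminus U_i)\subset U_i$. Put $h_i=\lambda_{g_i}$ and $Q_i=P_{U_i}$, so that $T_i=Q_iT_i$. Let $a=c\lambda_g$. If $gU\cap U=\emptyset$, take $\beta_i(a)=0$. Otherwise $g_i^{-1}gg_i$ fixes $Y\setminus U_i$ pointwise, so it preserves every $U_j$, and we take $\beta_i(a)=h_i^*ah_i$.
\end{proof}

\section{${\bf K_0}^+$}

We begin with the earlier result. For amalgamation over $\C$ it is due to Dykema and R\o rdam \cite{DR98}, who also treat the scale $\Sigma(A)$. Let $\Gamma\subset{\bf K_0}(A)$ be the subgroup generated by the images of ${\bf K_0}(A_1)$ and ${\bf K_0}(A_2)$.

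\begin{thm}[{\cite[Theorem 3.5]{I07}}]\label{thm:ivanov}
Assume (\ref{eq:av}), and let $\tau=\tau\circ E$ be a faithful tracial state of $A$. Suppose that every finite subset of $B\cap\ker\tau$ is conjugated into $\ker E$ by a reduced word with unitary letters. Then $\Gamma\cap{\bf K_0}(A)^+=\{\gamma\in\Gamma:\tau(\gamma)>0\}\cup\{0\}$.
\end{thm}

In the rest of this section $(A,e)$ is any pair with property (P), and $\mathcal L$ acts faithfully on a Hilbert space. We regard elements of $A^k$ as columns.

Call $b\in M_k(A)_+$ \emph{large} if $ex^*bxe\ge e$ for some $x\in A^k$. Equivalently, $ey^*ye\ge ce$ for some $y\in\overline{bA^k}$ and some $c>0$. The unit is large, and if $a\precsim b$ with $a$ large, then $b$ is large.

\begin{lemma}\label{lem:full}
Large elements are full.
\end{lemma}

\begin{proof}
Let $a=x^*bx$ satisfy $eae\ge e$, and apply (P) with $n\ge16\|a\|$. For each unit vector $\xi$ there is an $i$ with $\|Q_i\xi\|^2\le1/n$. For this $i$ we have $\|a^{1/2}h_i\xi\|\ge\|(1-Q_i)\xi\|-\|a\|^{1/2}\|Q_i\xi\|\ge\frac12$. So $\sum_ih_i^*ah_i$ is invertible.
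\end{proof}

By a \emph{system} we mean a finite list of pairs $(y_r,z_r)\in A^k\times A^k$, $1\le r\le m$, such that $y_r^*y_r=z_r^*z_r$ for all $r$ and $ey_1^*y_1e\ge ce$ for some $c>0$. The next lemma is the main step. It produces an approximately circular element with prescribed variances. We have no control over the elements $\beta_i(a)$, so we insert between two unitaries a weight that cancels their average.

\begin{lemma}\label{lem:key}
Given a system and $\eps>0$, there are $X\in\sum_{r,r'}y_rAz_{r'}^*$ and $L,R\in M_k(\mathcal L)$ such that
$$\|X-L-R^*\|<\eps,\quad\Big\|L^*L-\sum_rz_rz_r^*\Big\|<\eps,\quad\Big\|R^*R-\sum_ry_ry_r^*\Big\|<\eps.$$
If $y_r=z_r$ for all $r$, then $X=X^*$ and $L=R$. Given a finite list of systems, we can also arrange that $\|L^*L'\|<\eps$ whenever $L$ and $L'$ belong to different members of the list.
\end{lemma}

\begin{proof}
Adding zero pairs, we may assume that $m$ is a power of $2$. Let $n$ be a large power of $2$; the constants in $O(\cdot)$ below do not depend on $n$. List each pair $(\sqrt m\,y_r,\sqrt m\,z_r)$ exactly $n/m$ times, and rename the resulting pairs $(y_i,z_i)$, $1\le i\le n$. The sums in the statement become $\frac1n\sum_i z_iz_i^*$ and $\frac1n\sum_i y_iy_i^*$.

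Apply (P) to all the elements $y_i^*y_j$ and $z_i^*z_j$, with $\delta=n^{-2}$. Put $\beta_i=\beta_i(y_i^*y_i)=\beta_i(z_i^*z_i)$. Replace $\beta_i$ by a truncation of its real part, so that $0\le\beta_i\le\|y_i\|^2$, and $\beta_i\ge mc$ for the copies of the first pair. Since $T_i^*y_i^*y_iT_i$ satisfies the same bounds on the range of $1-Q_i$, this at most doubles the error. Now
$$\beta=\frac1n\sum_i\beta_i\ge c,$$
and $f=\beta^{-1/2}\in A$ commutes with every $Q_j$ and has norm $O(1)$. The rows ${\bf y}=(y_iT_i)_i$ and ${\bf z}=(z_iT_i)_i$ satisfy
\begin{equation}\label{eq:gram}
{\bf y}^*{\bf y}=\diag(\beta_i(1-Q_i))+O(1/n)={\bf z}^*{\bf z}.
\end{equation}
In particular their norms are $O(1)$.

Take a symmetric $n\times n$ Hadamard matrix, and let $\kappa=(\kappa_{ij})$ be obtained from it by replacing the diagonal with zeros. Thus $\kappa_{ij}=\pm1$ for $i\ne j$, and $\|\kappa\|\le\sqrt n+1$. Define
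\begin{gather*}
X=\frac1n\sum_{i,j}\kappa_{ij}\,y_ih_ifh_j^*z_j^*,\\
L=\frac1n\sum_{i,j}\kappa_{ij}\,y_iT_ifQ_jh_j^*z_j^*,\qquad R=\frac1n\sum_{i,j}\kappa_{ij}\,z_iT_ifQ_jh_j^*y_j^*.
\end{gather*}
For $i\neq j$ we have $1=(1-Q_i)(1-Q_j)+Q_j+Q_i$, and so
$$h_ifh_j^*=T_ifT_j^*+T_ifQ_jh_j^*+h_iQ_ifT_j^*.$$
Therefore $X-L-R^*=\frac1n{\bf y}(\kappa\otimes f){\bf z}^*=O(n^{-1/2})$.

Write $L={\bf y}S$, where $S$ is the column with entries $S_i=\frac1n\sum_j\kappa_{ij}fQ_jh_j^*z_j^*$. Note that $Q_iS_i=0$. If $d$ commutes with all the $Q_j$, then
$$S_i^*dS_i=\frac1{n^2}\sum_{j\ne i}z_jh_jQ_j\,fdf\,h_j^*z_j^*.$$
Taking $d=1$ gives $\|S\|=O(1)$. Taking $d=\beta_i$ and using (\ref{eq:gram}), we get
\begin{align*}
L^*L&=\frac1n\sum_jz_jh_jQ_j\,f\Big(\beta-\frac{\beta_j}n\Big)f\,h_j^*z_j^*+O(1/n)\\
&=\frac1n\sum_jz_j(1-T_jT_j^*)z_j^*+O(1/n)=\frac1n\sum_jz_jz_j^*+O(1/n).
\end{align*}
Here we used $f\beta f=1$, $h_jQ_jh_j^*=1-T_jT_j^*$ and $\|{\bf z}{\bf z}^*\|=O(1)$. The estimate for $R^*R$ is symmetric, and the assertion about $y_r=z_r$ is clear from the formulas.

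For several systems apply (P) once, to all inner products of their columns, and give each system its own block of $n$ unitaries. Then ${\bf y}^*{\bf y}'=O(1/n)$ for different blocks, so $L^*L'=O(1/n)$.
\end{proof}

To find systems we use the following form of a theorem of Cuntz and Pedersen.

\begin{thm}[{\cite[Theorem 1]{R09}}]\label{thm:cp}
Let $p,q$ be positive elements of a $C^*$-algebra, with $\tau(p)\le\tau(q)$ for every lower semicontinuous trace $\tau$ with values in $[0,\infty]$. For every $\eta>0$ there are elements $x_i$ with $(p-\eta)_+=\sum_{i=1}^\infty x_i^*x_i$ and $\sum_{i=1}^\infty x_ix_i^*\le q$.
\end{thm}

The last step of the next proof is the estimate from Haagerup's work on quasitraces \cite{H14}.

\begin{thm}\label{thm:comp}
Let $(A,e)$ have property (P), and let $a,b\in M_k(A)_+$. If $b$ is large and $d_\tau(a)<d_\tau(b)$ for all $\tau\in T(A)$, then $a\precsim b$.
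\end{thm}

\begin{proof}
Fix $\eps>0$, and put $a'=(a-\eps)_+$ and $p=\min(1,a/\eps)$, so that $pa'=a'$. By compactness of $T(A)$ there are $\delta>0$ and $0<\theta<1$ such that $q=\min(1,b/\delta)$ satisfies $\tau(p)\le\theta\tau(q)$ for all $\tau\in T(A)$. By Lemma \ref{lem:full}, $q$ is full, so a trace that is finite on $q$ is bounded. Thus Theorem \ref{thm:cp} applies to $p$ and $\theta q$. Given $\eta>0$, it yields finitely many $x_i\in M_k(A)$ with
$$\sum_ix_i^*x_i\ge p-2\eta,\qquad\sum_ix_ix_i^*\le\theta q.$$

Form a system as follows. The first pair is $(y,y)$, where $y\in\overline{bA^k}$ witnesses that $b$ is large and is scaled so that $\|y\|^2\le\eta$. The other pairs consist of a column of $x_i$ and the corresponding column of $|x_i|$. Lemma \ref{lem:key} gives $X\in\overline{bM_k(A)}$ with
$$\|X-L-R^*\|<\eta,\qquad L^*L\ge p-3\eta,\qquad\|R\|^2\le\theta+2\eta.$$
For every vector $\xi$ with $p\xi=\xi$ it follows that
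$$\|X\xi\|\ge\big((1-3\eta)^{1/2}-(\theta+2\eta)^{1/2}-\eta\big)\|\xi\|.$$
The constant $c$ on the right is positive for small $\eta$. Then $a'X^*Xa'\ge c^2a'^2$, so $a'\precsim X^*X\precsim XX^*\precsim b$. Since $\eps$ was arbitrary, $a\precsim b$.
\end{proof}

\begin{thm}\label{thm:K0}
Let $A$ be a tame amalgamated free product, or a reduced crossed product of a unital $C^*$-algebra by a group with an extreme boundary. Let $\gamma\in{\bf K_0}(A)$.
\begin{enumerate}
\item If $\tau(\gamma)>0$ for all $\tau\in T(A)$, then $\gamma\in{\bf K_0}(A)^+$.
\item If $0<\tau(\gamma)<1$ for all $\tau\in T(A)$, then $\gamma$ is the class of a projection in $A$.
\end{enumerate}
\end{thm}

\begin{proof}
Write $\gamma=[q]-[p]$. Adding $1$ to both projections, we may assume that $q$ is large. By Proposition \ref{prop:P} and Theorem \ref{thm:comp}, $p$ is equivalent to some $p'\le q$, and $\gamma=[q-p']$. In case (2) the same theorem gives $q-p'\precsim1$.
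\end{proof}

\begin{cor}\label{cor:K0}
Suppose that $(A,\tau)$ is as in Theorem \ref{thm:ivanov}, or that $A=C^*_r(G)$ with its canonical trace $\tau$, where $G$ is a nondegenerate amalgam with trivial amenable radical. Then
\begin{align*}
{\bf K_0}(A)^+&=\{\gamma\in{\bf K_0}(A):\tau(\gamma)>0\}\cup\{0\},\\
\Sigma(A)&=\{\gamma\in{\bf K_0}(A):0<\tau(\gamma)<1\}\cup\{0,[1]\}.
\end{align*}
\end{cor}

\begin{proof}
The trace $\tau$ is faithful. It is the only tracial state, by Proposition \ref{prop:tame}(b) in the first case and by \cite{BKKO17} in the second. Apply Theorem \ref{thm:K0}.
\end{proof}

\begin{remark}
In \cite[Corollary 3.6]{I07} the formula for ${\bf K_0}(C^*_r(G))^+$ requires that ${\bf K_1}(C^*_r(H))=0$ and that $gHg^{-1}\cap H=\{1\}$ for some $g$. Corollary \ref{cor:K0} applies even to the amalgam of \cite{IO17}, whose reduced algebra has a unique trace but is not simple.
\end{remark}

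\section{Simplicity, Strict Comparison and Selflessness}

The closest earlier result is the following.

\begin{thm}[\cite{GKPT26}]\label{thm:gkpt}
Let $\phi=\phi\circ E$ be a state of $A$ with faithful GNS representation. Assume (\ref{eq:av}), with $u,v_0,v_1$ in the centralizer of $\phi$. If $u^*Bu$ and $B$ are orthogonal with respect to $\phi$, then $(A,\phi)$ is selfless.
\end{thm}

We will use selflessness only through the next theorem, and refer to \cite{R25} for its definition.

\begin{thm}\label{thm:known}
Let $A$ be a simple, unital, infinite-dimensional $C^*$-algebra.
\begin{enumerate}
\item \cite{L25} If $A$ is pure and stably finite, then it has stable rank one.
\item \cite{R25,R26} For $\tau\in T(A)$, the pair $(A,\tau)$ is selfless if and only if $T(A)=\{\tau\}$ and $A$ has strict comparison.
\item \cite{O25} If $A$ is purely infinite, then it is selfless with respect to every state.
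\end{enumerate}
\end{thm}

\begin{prop}\label{prop:pure}
Let $(A,e)$ have property (P), and suppose that every nonzero element of $A_+$ is large. Then $A$ is simple and pure and has strict comparison. It is purely infinite if $T(A)=\emptyset$, and has stable rank one otherwise. It is selfless if it has at most one tracial state.
\end{prop}

\begin{proof}
A nonzero positive matrix has a nonzero diagonal entry, so it is large. Simplicity and strict comparison follow from Lemma \ref{lem:full} and Theorem \ref{thm:comp}, and strict comparison implies almost unperforation. It remains to prove almost divisibility. This implies that $A$ is infinite-dimensional, and Theorem \ref{thm:known} then gives the rest.

Let $a\in M_k(A)$ be a positive contraction. For $m\ge1$ let $\varphi_0,\dots,\varphi_m$ be a partition of unity on $[0,1]$, with $\varphi_r(t)=0$ for $|t-r/m|\ge1/m$. For each $r$ with $\varphi_r(a)\ne0$, form a system of pairs $(y,y)$. The first $y$ is a witness, of very small norm, that $\varphi_r(a)$ is large. The others are the columns of $\varphi_r(a)^{1/2}$. Apply Lemma \ref{lem:key} to two copies of each of these systems. We get self-adjoint elements $X_{rs}$, $s=1,2$, of norm at most $3$, in the hereditary subalgebra generated by $\varphi_r(a)$. Up to errors as small as we wish,
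$$X_{rs}\approx L_{rs}+L_{rs}^*,\qquad L_{rs}^*L_{r's'}\approx\delta_{rr'}\delta_{ss'}\varphi_r(a).$$
We have $\|[a,X_{rs}]\|\le6/m$, and these commutators are orthogonal for different $r$ of the same parity. So $\|[a,\sum_rX_{rs}]\|\le12/m$.

Let $m\to\infty$. In the sequence algebra $M_k(A)_\infty=\ell^\infty(M_k(A))/c_0(M_k(A))$ we obtain elements $X_s=L_s+L_s^*$ commuting with $a$, where $L_1,L_2\in M_k(\mathcal L)_\infty$ are isometries with orthogonal ranges. By the universal property of the Toeplitz--Cuntz algebra, $C^*(1,X_1,X_2)$ is a quotient of the $C^*$-algebra of two free semicircular elements. Hence it contains a unital copy of $C^*_r(\mathbb F_2)$.

Fix $N\ge1$ and choose $c_0\in C^*_r(\mathbb F_2)_+$ with $\frac1{N+1}<d_\tau(c_0)<\frac1N$. Strict comparison in $C^*_r(\mathbb F_2)$ \cite{AGKP25} gives $c_0^{\oplus N}\precsim1\precsim c_0^{\oplus(N+1)}$. So $c=ac_0$ satisfies $c^{\oplus N}\precsim a\precsim c^{\oplus(N+1)}$ in $M_k(A)_\infty$. Given $\eps>0$, choose $\delta>0$ and $x,x'$ with
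$$\|x^*(c-\delta)_+^{\oplus(N+1)}x-a\|<\eps,\qquad\|x'^*ax'-c^{\oplus N}\|<\delta.$$
Let $(c_m)$ be a positive lift of $c$. For large $m$ the element $c'=(c_m-\delta)_+\in M_k(A)$ satisfies $c'^{\oplus N}\precsim a$ and $(a-\eps)_+\precsim c'^{\oplus(N+1)}$. This is almost divisibility.
\end{proof}

We can now give the criterion.

\begin{thm}\label{thm:crit}
Let $A$ be a simple tame amalgamated free product, with $B_0$ as in Definition \ref{def:tame}. The following are equivalent.
\begin{enumerate}
\item For every nonzero $b\in B_+$ there is $x\in\Lambda$ such that $E(x^*bx)$ is invertible.
\item The same holds for every nonzero $b\in(B_0)_+$.
\item $A$ has strict comparison.
\item $A$ is pure.
\item The Cuntz semigroup of $A$ is almost unperforated.
\end{enumerate}
When they hold, $A$ is purely infinite or has stable rank one, and it is selfless if and only if it has at most one tracial state.
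\end{thm}

\begin{proof}
The implications (1)$\Rightarrow$(2), (3)$\Rightarrow$(5) and (4)$\Rightarrow$(5) are clear.

(5)$\Rightarrow$(1). Let $b\neq0$. By simplicity $1\precsim b^{\oplus m}$ for some $m$. Let $g\ge0$ be a nonzero continuous function on the circle whose support has Haar measure less than $1/(m+1)$, and put $c=g(\zeta)$. By (\ref{eq:zeta}) we have $eu^*cue=(\int g)\,e$, so $c$ is large. By (\ref{eq:zeta}) and Lemma \ref{lem:trace}, $\zeta$ is a Haar unitary for every $\tau\in T(A)$. Theorem \ref{thm:comp} therefore gives $c^{\oplus(m+1)}\precsim1\precsim b^{\oplus m}$. Hence $c\precsim b$, and $b$ is large. Choose $x_0\in\C(A)$ with $ex_0^*bx_0e\ge e$. For large $n$ the element $x=x_0t_0^n$ lies in $\Lambda$, and $E(x^*bx)\ge1$.

Now assume (2). We show that every nonzero $a\in A_+$ is large. Proposition \ref{prop:pure} then gives (3), (4) and the last assertion, since a selfless algebra has at most one trace \cite{R25}.

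For nonzero $c\in A_+$ and $i=1,2$ let
$$\mathcal B_i(c)=\{d\in(B_0)_+:\ e_iy^*ye_i\ge de_i\text{ for some }y\in\overline{cA}\}.$$
This set is hereditary and is invariant under $d\mapsto d_0^*dd_0$ for $d_0\in B_0$. Since $v_0e_2=e_1v_0e_2$, we have $v_0^*\mathcal B_1(c)v_0\subset\mathcal B_2(c)$.

We claim that $\mathcal B_1(c)$ contains finitely many elements with invertible sum. By simplicity $1=\sum_{r=1}^my_r^*y_r$ with $y_r\in\overline{cA}$. Let $\eps=1/(4m)$. Choose an admissible $w$ and self-adjoint $b_r\in B_0$ with $\|ew^*y_r^*y_rwe-b_re\|<\eps$. Then $\sum_rb_r\ge\frac34$, so the elements $d_r=(b_r-\eps)_+$ satisfy $\sum_rd_r\ge\frac12$. The element $y_rwd_r$ shows that $d_r^3\in\mathcal B_1(c)$, and the claim follows.

Since $A$ is simple, unital and infinite-dimensional, there are orthogonal nonzero positive $c_1,c_2\in\overline{aAa}$. By the claim there are contractions $d\in\mathcal B_2(c_2)$ and $d'\in\mathcal B_1(c_1)$ with $b=dd'd\neq0$. As $b\le d$, we have $b\in\mathcal B_1(c_1)\cap\mathcal B_2(c_2)$. Let $y_1,y_2\in\overline{aA}$ be the corresponding witnesses, so that $y_1^*y_2=0$.

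By (2) there is $x\in\Lambda$ with $E(x^*bx)\ge2$. Words of different lengths are orthogonal, so Lemma \ref{lem:words} gives
$$E(w^*x^*bxw)=E(w^*E(x^*bx)w)\ge2$$
for every admissible $w$. Choose $w$ so that $ew^*x^*bxwe$ is within $\frac12$ of $B_0e$. It is then within $1$ of $E(w^*x^*bxw)e$. Replacing $x$ by $xw\in\Lambda$, we may thus assume that $ex^*bxe\ge e$.

Write $x=x_1+x_2$, where $x_1$ collects the words that begin in $A_2^\circ$ and $x_2$ those that begin in $A_1^\circ$. Then $x_ie=e_ixe$. The element $y=y_1x_1+y_2x_2\in\overline{aA}$ satisfies
$$ey^*ye=\sum_{i=1}^2ex^*e_iy_i^*y_ie_ixe\ge\sum_{i=1}^2ex^*be_ixe=ex^*bxe\ge e.$$
So $a$ is large.
\end{proof}

The first corollary passes from the single letter $u$ in Theorem \ref{thm:gkpt} to the words allowed in \cite{I07}.

\begin{cor}
In case (b) of Proposition \ref{prop:tame}, suppose that $\phi$ has faithful GNS representation. Then $A$ is simple, pure and selfless. In particular, the algebras of Theorem \ref{thm:ivanov} have strict comparison and stable rank one.
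\end{cor}

\begin{proof}
For nonzero $a\in A_+$ choose $y$ with $\phi(y^*ay)=2$. Proposition \ref{prop:tame} gives $w$ with $ew^*y^*aywe\ge e$, so $a$ is large. Also $T(A)\subset\{\phi\}$. Apply Proposition \ref{prop:pure}.
\end{proof}

Next we show that a weak regularity property of $B$ makes the criterion automatic. Consider the following condition.
\begin{enumerate}
\item[($*$)] If $m\ge1$ and $b_1,b_2,\dots$ are positive matrices over $B$ with $1\precsim b_j^{\oplus m}$ for all $j$, then $1\precsim b_1\oplus\dots\oplus b_J$ for some $J$.
\end{enumerate}
It is a consequence of the corona factorization property. It holds, for example, if $B$ has finite decomposition rank or an almost unperforated Cuntz semigroup \cite{OPR12}.

\begin{cor}
If $B$ satisfies ($*$), then every simple tame amalgamated free product over $B$ is pure and has strict comparison.
\end{cor}

\begin{proof}
Let $0\ne b\in B_+$, and choose $x_1,\dots,x_m\in\C(A)$ with $\sum_rx_r^*bx_r\ge1$. Put $w_j=t_0^{n_j}$. If $n_j$ grows fast enough, then $x_rw_j\in\Lambda$, and the words that occur for different $j$ have different lengths. The diagonal entries of
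$$b_j=\big(E(w_j^*x_r^*bx_{r'}w_j)\big)_{r,r'}\in M_m(B)_+$$
have sum at least $1$, so $1\precsim b_j^{\oplus m}$. By ($*$) there are columns $c_j=(c_{jr})_r\in B^m$ such that $\sum_{j\le J}c_j^*b_jc_j$ is invertible. This sum is $E(x^*bx)$ for $x=\sum_{j,r}x_rw_jc_{jr}\in\Lambda$.
\end{proof}

For commutative coefficients no dimension restriction is needed. An extreme boundary is \emph{topologically free} if no $g\ne1$ fixes a nonempty open set pointwise. Groups that have one include nondegenerate free products, nonelementary torsion-free hyperbolic groups, and the Baumslag--Solitar groups $BS(m,n)$ with $|m|,|n|\ge2$ and $|m|\ne|n|$; see \cite{BIO20,O25}. The latter are exactly the $C^*$-simple Baumslag--Solitar groups \cite[Theorem 4.9]{I07}.

\begin{cor}\label{cor:minimal}
Let $G$ have a topologically free extreme boundary, and let it act minimally on a compact Hausdorff space $X$. Then $A=C(X)\rtimes_rG$ is simple and pure and has strict comparison. It has stable rank one if $X$ carries an invariant probability measure, and is purely infinite otherwise.
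\end{cor}

\begin{proof}
The algebra $A$ has a tracial state exactly when there is an invariant measure. By Propositions \ref{prop:P} and \ref{prop:pure} it suffices to show that every nonzero $a\in A_+$ is large.

Let $E$ be the canonical expectation onto $C(X)$. We may assume that $E(a)>4$ on a nonempty open set $W$. Choose $a'=a'^*$, supported on a finite set $S\ni1$ of group elements, with $\|a-a'\|<1$. Every minimal flow of an infinite discrete group has the separated covering property \cite{GTWZ21,Be20}. This means that there is a finite $D\subset G$ such that the sets $Sg$, $g\in D$, are disjoint and the sets $g^{-1}W$, $g\in D$, cover $X$. Take $\varphi_g\in C(X)_+$ vanishing outside $g^{-1}W$, with $\sum_g\varphi_g^2=1$, and put $x=\sum_{g\in D}\lambda_g\varphi_g$. Then $E(x^*x)=1$, and
$$E(x^*a'x)=\sum_{g\in D}\varphi_g^2\,\lambda_g^*E(a')\lambda_g\ge3.$$
Hence $E(x^*ax)\ge2$.

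Approximate $x^*ax$ within $\frac12$ by a finitely supported element. By topological freeness there is a nonempty open subset $U$ of the boundary with $gU\cap U=\emptyset$ for all $g\neq1$ in its support. Then $P_Ux^*axP_U\ge P_U$. Choose $h\in G$ with $hU_0\subset U$. The element $x\lambda_h$ shows that $a$ is large.
\end{proof}

\section{A Simple Monotracial Example without Strict Comparison}

We show that the conditions of Theorem \ref{thm:crit} do not follow from simplicity and uniqueness of trace.

\begin{thm}\label{thm:example}
Let $G$ be a countable residually finite group. There are a separable simple unital $C^*$-algebra $B$ with a unique tracial state, an action $\alpha$ of $G$ on $B$, and a nonzero $b\in B_+$, such that
\begin{equation}\label{eq:sum}
\sum_{g\in F}x_g^*\alpha_g(b)x_g
\end{equation}
is not invertible for any finite $F\subset G$ and any $x_g\in B$.

For $G=\mathbb F_2$ the algebra $B\rtimes_r\mathbb F_2=(B\rtimes\mathbb Z)*_B(B\rtimes\mathbb Z)$ is a simple tame amalgamated free product with a unique tracial state $\tau=\tau\circ E$. It does not have strict comparison, and it is neither pure nor selfless.
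\end{thm}

As in the examples of Villadsen \cite{Vi99} and R\o rdam \cite{Ro03}, the obstruction is topological. We impose on finite-dimensional representations, one at a time, relations that force simplicity and uniqueness of trace. Each relation involves finitely many group elements and leaves enough room to survive certain rank one deformations. The sums (\ref{eq:sum}) involve arbitrarily many group elements, and these deformations make them singular. We need the following rank criterion; a smaller gap is in fact sufficient.

\begin{thm}[{\cite[Theorem 4.6]{T09}}]\label{thm:toms}
Let $Z$ be a compact metrizable space of finite dimension, and let $a,c\in M_n(C(Z))_+$. If $\rank a(z)+\dim Z\le\rank c(z)$ for all $z\in Z$, then $a\precsim c$.
\end{thm}

Let $\mathfrak F$ be the universal unital $C^*$-algebra generated by elements $\xi_{l,g}$ of norm at most $2$, where $l\ge0$ and $g\in G$. Let $G$ act by $\alpha_h(\xi_{l,g})=\xi_{l,hg}$. Put $y=\xi_{0,1}$ and $b=y^*y$. Choose a sequence $a_1=b/4,a_2,a_3,\dots$ of positive contractions, each in the $C^*$-algebra of a specified finite set of generators. We require that it be dense in the positive contractions of $\mathfrak F$, closed under $a\mapsto(a-\frac12)_+$, and such that each term occurs infinitely often. Let $\eps_j=2^{-j}$, and let $\tr$ denote normalized traces.

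We define nonempty classes $\mathcal R_0\supset\mathcal R_1\supset\cdots$ of finite-dimensional unital covariant representations $(\sigma,U)$ of $\mathfrak F$, starting with the class of all of them. At step $j$ we may introduce a matrix $x_j$ of generators $\xi_{l,1}$, together with a finite set $W_j\subset G$. Put $F_0=\{1\}$, put $F_l=W_j$ if $\xi_{l,1}$ is an entry of $x_j$, and put $F_l=\emptyset$ for all other $l$.

At step $j$ let $W_j$ be the union of the sets $gF_l$ over the generators $\xi_{l,g}$ occurring in $a_j$. These $F_l$ are already determined, because the entries of $x_j,x_{j+1},\dots$ will be new. Let
$$\mu_j=\sup\{\tr\sigma(a_j):\sigma\in\mathcal R_{j-1}\}.$$
If $\mu_j=0$, put $\mathcal R_j=\mathcal R_{j-1}$. Otherwise choose integers $N=N_j$ and $n=n_j\ge1$ with
$$(1-\eps_j)N\mu_j<n<N\mu_j-2-2|W_j|.$$
Let $f_r(t)=\min(1,(Nt-r+1)_+)$, and put
$$p_j=\diag(f_1(a_j),\dots,f_N(a_j)),\qquad p_j'=\diag(f_2(a_j),\dots,f_N(a_j),0).$$
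Then $p_jp_j'=p_j'$, and the diagonal entries of $p_j$ add up to $Na_j$. In a representation $\sigma$ of dimension $d$ we therefore have
\begin{equation}\label{eq:rank}
\rank\sigma(p_j')\ge d\,(N\tr\sigma(a_j)-1).
\end{equation}
Let $x_j$ be an $N\times n$ matrix of distinct generators $\xi_{l,1}$, whose indices $l$ do not occur in $a_1,\dots,a_j$ or in $x_1,\dots,x_{j-1}$. Let $\mathcal R_j$ consist of those $(\sigma,U)\in\mathcal R_{j-1}$ for which
\begin{gather}
N\tr\sigma(a_j)>n+2+2|W_j|,\label{eq:c1}\\
\|\sigma(x_j^*x_j)-1\|<\eps_j,\qquad\|\sigma(x_j^*p_jx_j)-1\|<\eps_j.\label{eq:c2}
\end{gather}
This class is nonempty. Indeed, take $\sigma\in\mathcal R_{j-1}$ satisfying (\ref{eq:c1}). By (\ref{eq:rank}) we can redefine $\sigma(x_j)$ to be an isometry into the range of $\sigma(p_j')$, and redefine its translates by covariance. This does not affect the earlier conditions.

Let $I_j=\bigcap_{\sigma\in\mathcal R_j}\ker\sigma$. These ideals are invariant, proper and increasing. We define
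$$B=\mathfrak F\big/\,\overline{\textstyle\bigcup_jI_j}.$$

\begin{lemma}\label{lem:simple}
$B$ is simple and has a unique tracial state, and $b\ne0$ in $B$.
\end{lemma}

\begin{proof}
If $\mu_j=0$, then $a_j=0$ in $B$. If $\mu_j>0$, then $x_j^*p_jx_j\ge1-\eps_j$ and $\|x_j\|^2\le1+\eps_j$ in $B$, so $a_j$ is full. Every nonzero ideal contains a nonzero element $(a_i-\frac12)_+$, which is one of the $a_j$. Hence $B$ is simple. Since $\mu_1=1$, we have $b\neq0$.

Choose $\sigma_j\in\mathcal R_j$, and let $\tau$ be a weak$^*$ cluster point of $\tr\circ\sigma_j$. It defines a tracial state of $B$ with $\tau(a_j)\le\mu_j$. If $\tau'\in T(B)$ and $\mu_j>0$, then
$$(1-\eps_j)n_j\le\tau'(x_j^*p_jx_j)\le(1+\eps_j)N_j\tau'(a_j).$$
So $\tau'(a_j)\ge(1-\eps_j)^2(1+\eps_j)^{-1}\tau(a_j)$ for all $j$. Each term of the sequence recurs, so $\tau'\ge\tau$, and therefore $\tau'=\tau$.
\end{proof}

Fix $j$ and $(\sigma,U)\in\mathcal R_j$ of dimension $d$. For $k\ge1$ let $\Omega_k$ be the closed unit ball of $\C^{dk}$, and regard $M_d$ as a unital subalgebra of $M_{dk}$. Let $G$ act on $C(\Omega_k^G,M_{dk})$ by $(gf)(\omega)=U_gf(g^{-1}\omega)U_g^*$, where $(g^{-1}\omega)_h=\omega_{gh}$.

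\begin{lemma}\label{lem:deform}
For large $k$ there is a unital equivariant $*$-homomorphism $\pi_k:\mathfrak F\to C(\Omega_k^G,M_{dk})$ that vanishes on $I_j$ and satisfies $\pi_k(y)(\omega)=(1-\omega_1\omega_1^*)\sigma(y)$.
\end{lemma}

\begin{proof}
It suffices to arrange that conditions (\ref{eq:c1}) and (\ref{eq:c2}) of steps $1,\dots,j$ hold at every point $\omega$. Then the direct sum of the evaluations of $\pi_k$ over a finite orbit is covariant and belongs to $\mathcal R_j$. The finite orbits are dense in $\Omega_k^G$ because $G$ is residually finite, so $\pi_k(I_j)=0$.

For finite $W\subset G$ let $\mathcal D_W=\prod_kC(\Omega_k^W,M_{dk})$. Let $J_W$ be the ideal of sequences $(f_k)$ with $\sup_\omega\tr(f_k(\omega)^*f_k(\omega))\to0$. An equivariant homomorphism is determined by an arbitrary choice, of norm at most $2$, of the images of the $\xi_{l,1}$. We choose these so that $(\pi_k(\xi_{l,1}))_k$ lies in $\mathcal D_{F_l}$ and is congruent to the constant $\sigma(\xi_{l,1})$ modulo $J_{F_l}$. For $l=0$ we use the stated formula. Generators that do not occur in $y,x_1,\dots,x_j$ are sent to their constant values. The matrices $x_i$, $i\le j$, are treated in order.

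Consider a step $i$ with $\mu_i>0$. Write $W,N,n,\eps$ for its data, and $\mathcal D=\mathcal D_W$, $J=J_W$. The images of $a_i,p_i,p_i'$ are already defined over $\mathcal D$, and are congruent modulo $J$ to their images under $\sigma$. Denote the last two by $p,p'$. After discarding finitely many $k$, condition (\ref{eq:c1}) holds at every point. For $x\in M_{N\times n}(\mathcal D)$ put
$$\Theta(x)=(x^*x-1)\oplus(x^*px-1).$$
We need $x\equiv\sigma(x_i)$ modulo $J$ with $\|\Theta(x)\|<\eps$. The entries of such an $x$ automatically have norm at most $2$.

\emph{Step 1. For every $x\in M_{N\times n}(\mathcal D)$ and $\delta>0$ there is $v\in\mathcal D^N$ with $v^*v=1$, $pv=v$ and $\|x^*v\|\le\delta$.}

Work with a fixed $k$, and put $K=dk$ and $c=(p'(\delta^2-xx^*)p')_+$. At each point, $p'(\delta^2-xx^*)p'$ is positive definite on the intersection of the range of $p'$ with $\ker(x^*p')$. By (\ref{eq:rank}) and (\ref{eq:c1}),
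$$\rank c\ge\rank p'-nK>K+2K|W|=K+\dim\Omega_k^W.$$
Theorem \ref{thm:toms} gives a column $r$ with $r^*cr=1$. Put $\tilde v=p'cr$. Then $\tilde v^*(\delta^2-xx^*)\tilde v=r^*c^3r$, which is positive and invertible. Hence $\tilde v^*\tilde v$ is invertible, and $v=\tilde v(\tilde v^*\tilde v)^{-1/2}$ has the required properties.

\emph{Step 2. There is a path $x(t)$, $0\le t\le1$, with $x(0)=\sigma(x_i)$, $\|\Theta(x(1))\|<\eps$, and $\|\Theta(x(t))+J\|<\eps$ for all $t$.}

Given $x$, take $v$ from Step 1, and replace the $m$-th column $x^{(m)}$ of $x$ by $x^{(m)}\cos\theta+v\sin\theta$, where $0\le\theta\le\pi/2$. Let $D_\theta\in M_n(\C)$ be diagonal, with $\cos\theta$ in position $m$ and $1$ elsewhere. Up to an error of norm at most $2\delta$, the new value of $\Theta$ is $(D_\theta\oplus D_\theta)\Theta(x)(D_\theta\oplus D_\theta)$. Starting from $\sigma(x_i)$, do this for $m=1,\dots,n$ in turn. Along the resulting path $\|\Theta+J\|\le\|\Theta(\sigma(x_i))+J\|+2n\delta$, and at its end $\|\Theta\|\le2n\delta$. Both bounds are less than $\eps$ for small $\delta$.

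\emph{Step 3.} We finish with the standard cone lifting argument (cf.\ \cite{R26}). The inequalities in Step 2 are strict, so we may assume that $x(t)=\sum_\nu z_\nu t^\nu$ is a polynomial. Let $(h_\lambda)$ be an approximate unit of $J$ that is quasicentral in $\mathcal D$. Put $x_\lambda=\sum_\nu z_\nu h_\lambda^\nu$, which is congruent to $x(0)$ modulo $J$. Sending $t$ to $(h_\lambda)$ defines a $*$-homomorphism from $C([0,1],\mathcal D)$ to the algebra of bounded nets in $\mathcal D$ modulo null nets. It vanishes on $C_0([0,1),J)$. Therefore
$$\limsup_\lambda\|\Theta(x_\lambda)\|\le\max\Big(\|\Theta(x(1))\|,\ \sup_t\|\Theta(x(t))+J\|\Big)<\eps,$$
and we take a suitable $x_\lambda$ as the image of $x_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
In view of Lemma \ref{lem:simple}, for the first part it remains to consider (\ref{eq:sum}). Suppose that such a sum is invertible in $B$, and lift the $x_g$ to $\mathfrak F$. The lifted sum is invertible modulo some $I_j$, and hence under a homomorphism $\pi=\pi_k$ from Lemma \ref{lem:deform}.

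Fix a unit vector $\eta\in\C^{dk}$, and set the coordinates outside $F$ equal to $0$. For $\omega\in\Omega_k^F$ and $g\in F$ put $\psi_g(\omega)=\sigma(y)U_g^*\pi(x_g)(\omega)\eta$. Then
$$\pi(\alpha_g(y)x_g)(\omega)\eta=U_g(1-\omega_g\omega_g^*)\psi_g(\omega).$$
Let $\rho$ be the radial retraction of $\C^{dk}$ onto $\Omega_k$. By Brouwer's theorem the map $\omega\mapsto(\rho(\omega_g+\psi_g(\omega)))_{g\in F}$ has a fixed point $\omega$. For each $g$, either $\psi_g(\omega)=0$, or $\omega_g$ is a unit vector and $\psi_g(\omega)$ is a multiple of it. In both cases $(1-\omega_g\omega_g^*)\psi_g(\omega)=0$. So the image of (\ref{eq:sum}) at $\omega$ annihilates $\eta$, a contradiction.

Now let $G=\mathbb F_2$. By \cite{HS86} the algebra $A=B\rtimes_r\mathbb F_2$ is simple, and its only tracial state is the composition of $E$ with the trace of $B$. It is tame by Proposition \ref{prop:tame}(a). Every $x\in\Lambda$ is a finite sum $\sum_g\lambda_g^*x_g$, and then $E(x^*bx)$ is the sum (\ref{eq:sum}). So condition (1) of Theorem \ref{thm:crit} fails. Hence $A$ is not pure and does not have strict comparison, and therefore it is not selfless.
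\end{proof}

\begin{remark}
The example shows that ``large'' cannot be replaced by ``full'' in Theorem \ref{thm:comp}. By Theorem \ref{thm:K0}, the order on its ${\bf K_0}$ is nevertheless determined by the trace. We leave open whether Theorems \ref{thm:K0} and \ref{thm:crit} hold under Avitzour's condition alone, with $B_0=B$ in the latter.
\end{remark}

\end{document}
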